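\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sfl}{sf}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Index theorem for $\Z/2$-harmonic spinors with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed spin 4-manifold. This paper constructs a Kuranishi structure for the $\Z/2$-harmonic spinors on $M$ which are nondegenerate away from finitely many conical points, and computes its virtual dimension. Each point contributes through the signature of its link and a spectral flow. For a generic metric, the virtual dimension is the true dimension. A node of the branching surface lowers it by 4, and a simple zero of the leading coefficient lowers it by 7. Every cone occurs for an open set of metrics and twisting connections.
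\end{abstract}
\maketitle

\section{Introduction and Main theorem}
Let $M$ be a closed connected spin 4-manifold and $E\to M$ an $SU(2)$-bundle. We put
\begin{align*}
\mathcal{X}&=\{\mbox{Riemannian metrics on }M\},\\
\mathcal{B}&=\{\mbox{connections on }E\},\\
\mathcal{P}&=\mathcal{X}\times\mathcal{B}.
\end{align*}
Each $p=(g,b)\in\mathcal P$ gives a Dirac operator $D$ between the real rank 4 bundles $W^\pm=\re(S^\pm\otimes E)$, labelled so that $\Lambda^+$ acts on $W^+$. When $E$ and $b$ are trivial, this is the spin Dirac operator. All dimensions and indices below are real.

A $\Z/2$-harmonic spinor consists of a closed set $\Sigma$, a flat Euclidean line bundle $\mathcal I$ on $M-\Sigma$, and a nonzero $H^1$-section $\psi$ of $W^+\otimes\mathcal I$ with $D\psi=0$. It is \emph{nondegenerate} at a point of $\Sigma$ if, near that point, $\Sigma$ is a smooth surface around which $\mathcal I$ has monodromy $-1$, and $|\psi|$ is comparable to $\mathrm{dist}(\cdot,\Sigma)^{1/2}$. We do not require $\Sigma$ to be orientable, and zeros of $\psi$ outside $\Sigma$ are unrestricted.

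These spinors arise as limits of divergent sequences of solutions to gauge-theoretic equations, as shown by Taubes \cite{Ta1,Ta2} and by Haydys and Walpuski \cite{HW}. In dimension 3, Takahashi gave the nondegenerate ones a Kuranishi structure \cite{T1} and proved that its virtual dimension is zero \cite{T2}; see also Parker \cite{Pa}. In dimension 4, \cite{T2} computes the index for a torus with trivial normal bundle, assuming a Fredholm property. He, Parker and Walpuski \cite{HPW}, building on Bera and Walpuski \cite{BW}, have since treated every spinor that is nondegenerate along all of $\Sigma$. In our conventions, and before dividing by scaling, their index is
\begin{equation}\label{iota}
\iota(\Sigma)=-c_2(E)-\tfrac14\sigma(M)+\tfrac12\chi(\Sigma)+\tfrac54e(\Sigma),
\end{equation}
where $e(\Sigma)$ is the normal Euler number. They ask what happens when $\Sigma$ is singular, or when $\psi$ vanishes to higher order at some points. Haydys, Mazzeo and Takahashi \cite{HMT} studied the linear problem for graphs in 3-manifolds. This paper treats both kinds of degeneration in dimension 4, for the nonlinear problem, provided they are conical.

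A \emph{cone} $C$ is a $\Z/2$-harmonic spinor $\psi_C$ on $\R^4$ which is homogeneous of some degree $\alpha$, branches along the cone over a nonempty link $L\subset S^3$, and is nondegenerate away from $0$. We call $\psi$ \emph{conical} if it is nondegenerate along $\Sigma^\circ=\Sigma-\{x_1,\dots,x_n\}$ and approaches a cone $C_i$ at each $x_i$ at a positive rate $\epsilon$. We fix finite dimensional families $\mathcal C_1,\dots,\mathcal C_n$ of cones and denote by $\mathfrak M$ the moduli space of conical $(p,\Sigma,\psi)$ with $C_i\in\mathcal C_i$. The points $x_i$ are part of the data, and both they and the cones may move. Section 2 gives the precise definitions. The deformations in $\mathfrak M$ have H\"older regularity: their surfaces $\Sigma^\circ$ are of class $C^{1,1/4}$.

\begin{theorem}\label{kur}
Let $(p_0,\Sigma,\psi)$ be conical, and let the rate $\epsilon$ be sufficiently small. Then there are
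\begin{itemize}
\item[a).] finite dimensional vector spaces $\mathbb K_0,\mathbb K_1$ and a ball $\mathbb O\subset\mathbb K_0$ around $0$,
\item[b).] a neighborhood $\mathcal U\subset\mathcal P$ of $p_0$ and a smooth map $f:\mathcal U\times\mathbb O\to\mathbb K_1$,
\end{itemize}
together with a homeomorphism over $\mathcal U$ from $f^{-1}(0)$ onto a neighborhood of $(p_0,\Sigma,\psi)$ in $\mathfrak M$.
\end{theorem}

Orient each link $L_i$. Let $\sigma(L_i)$ and $\nul(L_i)$ be its signature and nullity; the positive Hopf link has $\sigma=-1$ and $\nul=0$. Define $\iota(\Sigma^\circ)$ by \eqref{iota}, with $e(\Sigma^\circ)$ taken relative to the Seifert framings. Let $\sfl(C_i)$ be the spectral flow on $S^3$ of Definition \ref{sf}. Our main result is the following.

\begin{theorem}\label{main}
The virtual dimension is
\[
\dim\mathbb K_0-\dim\mathbb K_1=\iota(\Sigma^\circ)+\sum_{i=1}^n\Big(4+\dim\mathcal C_i-\sfl(C_i)-\frac{1+\sigma(L_i)-\nul(L_i)}2\Big).
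\]
\end{theorem}

Transversality can be achieved by varying the metric alone. In particular, the next theorem applies to the untwisted Dirac operator of \cite{T2}. We know of no reference for it even when $n=0$.

\begin{theorem}\label{gen}
Fix $b$ and the families $\mathcal C_i$. For $g$ in a residual subset of $\mathcal X$, every conical spinor for $(g,b)$ lies in a chart of Theorem \ref{kur} in which $f((g,b),\cdot)$ is transverse to $0$, and the solutions for $(g,b)$ in this chart form a manifold of the dimension given by Theorem \ref{main}.
\end{theorem}

We evaluate the formula for the two simplest degenerations. A \emph{node} is a point whose cone is $(\sqrt{\ell_1\ell_2},0)$ up to symmetry, where $\ell_1,\ell_2$ are complex linear forms on $\C^2$ with distinct, non-orthogonal kernels. A \emph{simple zero} is a point whose cone branches along a plane and has a generic linear function as its leading coefficient. These cones form families of dimensions 10 and 16 (Section 4).

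\begin{theorem}\label{explicit}
Suppose that the singular points are $\delta$ nodes and $\kappa$ simple zeros. Let $\Sigma'$ be the closed surface obtained from $\Sigma$ by replacing each node with the annulus $\{\ell_1\ell_2=\mathrm{const}\}$. Then
\[
\dim\mathbb K_0-\dim\mathbb K_1=\iota(\Sigma')-4\delta-7\kappa .
\]
\end{theorem}

\begin{remark}
The naive counts give 2 in both cases: a node is one complex condition on a holomorphic curve, and the leading coefficient is a section of a rank 4 bundle over a surface. Two orthogonal complex lines cost 6 instead of 4, so the local term is not determined by the topology of the cone.
\end{remark}

\begin{cor}\label{persist}
For every $M$, $E$ and every cone $C$, there is a nonempty open subset of $\mathcal P$ all of whose elements admit a $\Z/2$-harmonic spinor with a singular point whose cone is $C$ up to symmetry. In particular, generic parameters do not make all branching sets smooth.
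\end{cor}

Section 2 proves Theorem \ref{kur}, with one estimate deferred to the appendix. Sections 3 and 4 compute the index, and Section 5 proves Theorem \ref{gen} and Corollary \ref{persist}. We do not treat non-isolated singularities, or tangent cones that are degenerate away from the vertex.

The treatment of moving cones follows that for calibrated submanifolds \cite{Jo,Mo,En}, where Ohst \cite{Oh} also expressed an index through spectral flow. We avoid the loss of derivatives with diffeomorphisms that are isometric in the normal directions and smoothed at the scale of the distance to $\Sigma$. Sun \cite{Su} used such diffeomorphisms for nondegenerate 1-forms, developing ideas of Donaldson \cite{Do2} and Parker.

\section{Preliminary: Linearization of $\mathfrak M$}
\subsection{Background properties and notations}
We drop $\mathcal I$ from the notation, and we identify spinors for different metrics as in \cite{BG}. In the linear theory, $M$ need only be oriented, and $W$ may be any Clifford module on $M-\Sigma$ which has the form $\re(S\otimes E)\otimes\mathcal I$ locally on $M$. The bundles $\mathfrak{su}(E)$ then glue to a bundle $\mathfrak g$ on $M$. In the setting of Section 1, $p_1(\mathfrak g)=-4c_2(E)$.

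Near a smooth point of $\Sigma$, take Fermi coordinates $(x,r,\theta)$ and an oriented orthonormal frame with $e_1,e_2$ spanning the normal bundle $N$. Clifford multiplication by $I=e_2e_1$ is a complex structure. Put $z=re^{I\theta}$ and $K=I\partial_\theta-\frac12$. Then $D=\mathring D+O(r)\nabla+O(1)$, where
\begin{equation}\label{model}
\mathring D(r^{-1/2}u)=r^{-1/2}\big(e_r(\partial_r+K/r)+D_\Sigma\big)u,\qquad D_\Sigma=e_3\partial_{e_3}+e_4\partial_{e_4}.
\end{equation}
On each normal circle $K$ has integer spectrum. It anticommutes with $e_r$ and commutes with $D_\Sigma$. Its kernels $\{e^{-I\theta/2}c\}$ form rank 4 bundles $R^\pm$ over $\Sigma$. Two metrics are \emph{adapted} to each other if they have the same normal planes along $\Sigma$ and agree on them. Formula \eqref{model} holds for all such metrics with the same $r$ and $K$.

A harmonic spinor in $H^1$ has a polyhomogeneous expansion in the terms $r^{j+1/2}\log^kr$, with smooth coefficients and leading term $z^{1/2}d(x)$ \cite{Maz,HMT,Pa}. In particular, it belongs to the space $X^\infty$ of sections $z^{1/2}d+\psi_R$ such that $d$ is smooth, and $\psi_R$ and all its derivatives along vector fields tangent to $\Sigma$ are $O(r^{5/4})$. Nondegeneracy means $d\neq0$.

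A \emph{condition} is an $I$-invariant rank 2 subbundle $V\subset R^+$. Its adjoint is $V^\dagger=e_rV^\perp\subset R^-$. A nowhere zero $d$ defines a condition $V_d\cong N$, spanned by the coefficients of the normal derivatives
\[
\partial_\eta(z^{1/2}d)=\tfrac12z^{-1/2}\eta d,\qquad \eta=\eta_1+I\eta_2\in N .
\]
This is the kernel of the map $\mathcal T_{d^\pm}$ in \cite{T2}. Let $H_V$ consist of the sections $\phi=\phi_0+r^{-1/2}u$, where $\phi_0\in H^1$ and $u$ is an $H^1$-section of $R^+$ on $\Sigma\times[0,r_0)$, supported near $r=0$, whose trace $B(\phi)=u|_{r=0}$ lies in $V$. If the trace is zero, then $\phi\in H^1$ by Hardy's inequality. Since $R^+$ is the untwisted bundle $W^+|_\Sigma$ up to sign, the projection onto $V^\perp$ extends to a smooth endomorphism $\Pi$ of $W^+$.

The following local statement is essentially contained in \cite{BW}. We include a proof of the form that we need.

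\begin{pro}\label{local}\ \\
a). $\phi\in H_V$ if and only if $\phi$, $D\phi$ and $r^{-1}\Pi\phi$ are in $L^2$. The $H_V$-norm on a ball is bounded by the graph norm on a larger ball, and $H_V\to L^2$ is locally compact.\\
b). The adjoint of $D$ on $H_V$ is $D$ on $H_{V^\dagger}$.
\end{pro}
\begin{proof}
Let $\phi,D\phi\in L^2$, with support in a coordinate ball. Interior estimates give $r\nabla\phi\in L^2$, so $\mathring D\phi\in L^2$. Write $\phi=r^{-1/2}(u+u')$ with $Ku=0$ and $u'\perp\ker K$. The operator $\mathring D$ respects this splitting.

Mollify $u'$ in $x$. On a mode $K=k\ne0$, Hardy's inequality gives $\|u'/r\|\le(|k|-\frac12)^{-1}\|(\partial_r+k/r)u'\|$; the solution $r^{-k}$ with $k\geq1$ is excluded because it is not in $L^2$. So the mollified $r^{-1/2}u'$ is in $H^1$. Sections supported away from $\Sigma$ are dense in $H^1$, so the Weitzenb\"ock formula bounds the $H^1$-norm by the graph norm. By Friedrichs' lemma, $r^{-1/2}u'\in H^1$.

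On $u$ we have the ordinary Dirac operator $e_r\partial_r+D_\Sigma$ on a manifold with boundary. For a unit vector $\xi\in T\Sigma$, both $e_r\xi$ and $Ie_r\xi$ are skew. Hence $e_r\xi$ interchanges $V$ and $V^\perp$. A local boundary condition with this property is elliptic \cite[Section 7]{BB}: if $u$ is in the maximal domain and its distributional trace lies in $V$, then $u\in H^1$, with an estimate. If $r^{-1}\Pi\phi\in L^2$, the trace does lie in $V$. The converse is Hardy's inequality, and compactness is Rellich's theorem. Finally, the boundary term in Green's formula is $-\int_\Sigma\langle e_rB\phi,B\zeta\rangle$. This and the same regularity statement for $V^\dagger$ give b).
\end{proof}

\subsection{Cones and cylindrical ends}
On $\R^4-0$, put $t=-\log|x|$. After multiplying spinors by $|x|^{3/2}$, conformal covariance turns $D$ into
\[
e_t(\partial_t+A+\tfrac32)\quad\mbox{on }\R\times S^3 .
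\]
Let $V$ be a $t$-independent condition along $\R\times L$. The proof of Proposition \ref{local} applies to $A$, and the adjoint condition is $e_te_rV^\perp=V$. So we obtain a self-adjoint operator $A_V$ with discrete spectrum, as in the 3-dimensional theory \cite{T2,HMT}. Its $\beta$-eigenspace consists of the harmonic spinors on $\R^4-0$ that are homogeneous of degree $\beta$ and locally in $H_V$.

Let $\rho>0$ be a function on $M^\circ=M-\{x_i\}$ equal to $|x|$ in normal coordinates around each $x_i$. Put $\hat g=\rho^{-2}g$ and $\hat\psi=\rho^{3/2}\psi$. Function spaces on $M^\circ$ refer to $\hat g$, with uniform bounds along the ends in the case of pointwise norms. For a space $U$ of spinors we write $U_\beta=\rho^{\beta+3/2}U$, where $\beta$ may depend on the end.

\begin{definition}\label{conical}
A \emph{family of cones} is a manifold $\mathcal C$ of cones of one degree, invariant under the symmetry group $Spin(4)\times\mathbb H^*$ of the flat equation. We require that near each $C\in\mathcal C$ there be a smooth family of diffeomorphisms $\Psi_{C'}$ of $S^3$, with $\Psi_C=\mathrm{id}$, taking $L$ to $L'$ and normal planes isometrically to normal planes, such that $\Psi_{C'}^*\psi_{C'}\in X^\infty$ depends smoothly on $C'$. A single orbit is an example.

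The spinor $\psi$ \emph{approaches $C_i$ at rate} $\epsilon\in(0,1)$ if, in a trivialization of $E$ near $x_i$, the end has a parametrization $G_i=\mathrm{id}+O(e^{-\epsilon t})$, with all derivatives, such that $G_i^{-1}(\Sigma)$ is the cylinder over $L_i$, the metric $G_i^*\hat g$ is adapted to the product metric, and $G_i^*\hat\psi-\hat\psi_{C_i}\in X^\infty_{\alpha_i+\epsilon}$.
\end{definition}

Write $[\phi]_s$ for the root mean square of $\phi$ on the Euclidean annulus $s/2<|x|<s$.

\begin{pro}\label{cyl}\ \\
a). Suppose that the metric, the connection and $V$ converge to product data on the ends, and that $\beta$ is not an eigenvalue of the limiting $A_V$ on any end. Then $D:(H_V)_\beta\to L^2_\beta$ is Fredholm. Its index $\ind_\beta$ is invariant under deformations of such data and additive under gluing of matching ends. The index of $\partial_t+A_t$ on a full cylinder, with invertible limits, is the spectral flow of $A_t$, counting upward crossings positively.\\
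b). On a flat cone, let $\phi$ be locally in $H_V$, with $[\phi]_s=O(s^{\beta_1})$ and $[D\phi]_s=O(s^{\beta_2-1})$ as $s\to0$. If $\beta_2>\beta_1$ is not an eigenvalue, then $\phi$ is a sum of homogeneous solutions with degrees in $[\beta_1,\beta_2)$ and a remainder $\phi'$ with $[\phi']_s=O(s^{\beta_2})$. All terms are bounded linearly by the constants in the hypotheses.
\end{pro}
\begin{proof}
Nearby conditions are carried to each other by smooth orthogonal automorphisms of $W^+$ that commute with $I$ along $\Sigma$. These identify the spaces $H_V$, so we may regard the operators as a continuous family on a fixed domain. On a product cylinder, $H_V=H^1(\R;L^2)\cap L^2(\R;\mathrm{dom}A_V)$. Expansion in eigenvectors shows that $\partial_t+A_V-\beta$ is invertible, and that its inverse is convolution with a kernel of operator norm at most $e^{-c|t|}$. This fact and Proposition \ref{local} are the inputs to the usual parametrix, gluing and spectral flow arguments \cite[Chapter 3]{Do1}, \cite{RS}, which give a). For b), apply this convolution at the weight $\beta_2$ to a cutoff of $D\phi$, subtract the result from $\phi$, and expand the remaining harmonic spinor in eigenvectors.
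\end{proof}

A constant spinor identifies the flat operator $D$ with $d+\sqrt2d^*:\Lambda^0\oplus\Lambda^+\to\Lambda^1$. For this operator, along any surface, there is a natural condition $V_H$, spanned by the forms $\re(c\,z^{-1/2}dz\wedge dw)$. Here $dz$ and $dw$ are normal and tangential $(1,0)$-forms. Along the cone over an oriented link, take the coordinate $z$ given by the Seifert framing, and take $dw$ with real part $dt$. Define $d_H$ by
\[
z^{1/2}d_H=\re(z^{1/2}dz\wedge dw).
\]
This is well defined up to sign, because $\mathcal I$ is trivial on the Seifert longitudes. Also $V_{d_H}=V_H$.

\begin{definition}\label{sf}
Let $C$ have degree $\alpha$ and leading coefficient $d$. For small $\epsilon>0$, $\sfl(C)$ is the spectral flow of $A_{V_{d_s}}-\beta_s$, where $d_s$ is a path of nowhere zero coefficients from $d$ to $d_H$, and $\beta_s$ runs from $\alpha+\epsilon$ to $-2-\epsilon$.
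\end{definition}

The space of maps $L\to S^3$ is connected and simply connected, so a path exists and its choice is irrelevant. The choice of constant spinor is also irrelevant, since changing it is an isospectral deformation.

\subsection{Complex cones}
On $\C^2$ with coordinates $(z,w)$, a section of $W^+$ is a pair of complex functions $(f,h)$, and the Dirac equation reads
\begin{equation}\label{flat}
\partial_{\bar z}f=\partial_wh,\qquad\partial_{\bar w}f=-\partial_zh .
\end{equation}
Along a complex curve, $I=\diag(i,-i)$. We choose the constant spinor so that $(f,0)$ corresponds to $\re(f\,dz\wedge dw)$. Then the condition $V_H$ says that $h\in H^1$.

Let $P$ be a product of $m$ pairwise independent linear forms. The cone $(\sqrt P,0)$ has $V_d=V_H$. Let $\nu(\beta)$ be the multiplicity of $\beta(\beta+2)$ for the scalar Laplacian on $H^1(S^3-L;\mathcal I)$.

\begin{pro}\label{spec}
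For $\beta\ge-2$, the multiplicity of $\beta$ in $A_{V_H}$ is
\[
2\,\#\{\mbox{monomials in $z,w$ of degree }\beta+m/2\}+2\nu(\beta).
\]
\end{pro}
\begin{proof}
Let $(f,h)$ be a solution of degree $\beta$. If $h=0$, then $f\sqrt P$ is holomorphic and locally $L^2$ on $\C^2-0$, so it is a homogeneous polynomial. Every such polynomial occurs. In general $h$ is a scalar harmonic function, and $h\ne0$ forces $\beta>0$.

It remains to show that every such $h$ occurs. We may assume that $h$ has weight $k$ under the Hopf action. Then $(\bar z\partial_{\bar z}+\bar w\partial_{\bar w})h=qh$ with $q=(\beta-k)/2$, and $q>-1$ because $k^2\le\beta(\beta+2)$. The function $f=(\bar z\partial_wh-\bar w\partial_zh)/(q+1)$ solves \eqref{flat}, and $(f,h)$ is locally in $H_{V_H}$ by Proposition \ref{local}.
\end{proof}

For $m=1$, separation of variables shows that the scalar degrees lie in $\frac12+\Z$. The functions of degree $\frac12$ are spanned by $z^{1/2}$ and $\bar z^{1/2}$. Those of degree $\frac32$ are spanned by their products with $w,\bar w$ and by $z^{3/2},\bar z^{3/2}$. The group $\mathbb H^*$ acts transitively on constant conditions. Thus, for a plane with any constant condition,
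\begin{equation}\label{plane}
\mbox{the eigenvalues in $[-2,\tfrac32]$ are $-\tfrac12,\ \tfrac12,\ \tfrac32$, with multiplicities $2,\ 8,\ 18$.}
\end{equation}

\subsection{Linearization and proof of Theorem \ref{kur}}
Let $\psi$ be conical and $V=V_d$. Decrease $\epsilon$ so that on each end $(\alpha_i,\alpha_i+\epsilon]$ contains no eigenvalue. Parametrize the ends by the maps $G_i$. We use the exponential map and Fermi coordinates of a reference metric which is adapted to $\hat g$ and is a product on the ends. The function $r$ is truncated away from $\Sigma$.

Fix $\gamma=\frac14$. Let $r^aC_e^k$ consist of the sections whose scale invariant $C^{k,\gamma}$-norm on each ball $B(y,r(y)/2)$ is $O(r(y)^a)$. For a section $u$ over $\Sigma^\circ$, let $\mathcal Eu(x,z)$ be its mollification in $x$ at scale $|z|$, with an even kernel, patched by a partition of unity and cut off away from $\Sigma$. For $u\in C^{j,\gamma}$ with $j=0,1$, we have $|\mathcal Eu-u|\le Cr^{j+\gamma}$ and $|\nabla^k\mathcal Eu|\le Cr^{j+\gamma-k}$ for $k>j$. Define
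\begin{align*}
X&=\{z^{1/2}\mathcal Ed'+\phi'\mid d'\in C^\gamma,\ \phi'\in r^{1/2+\gamma}C^1_e\},\qquad Y=r^{\gamma-1/2}C^0_e,\\
\mathcal A&=\{u\mbox{ bounded}\mid\nabla u\in r^{\gamma-1}C_e^0\}.
\end{align*}
The space $\mathcal A$ is a Banach algebra of $C^\gamma$-functions. Its elements vanishing on $\Sigma$ lie in $r^\gamma C^1_e$.

Consider an adapted metric with coefficients in $\mathcal A$ and a connection with coefficients in $r^{\gamma-1}C^0_e$. The normal part of \eqref{model} annihilates $z^{1/2}$ times a constant. The other normal derivatives in $D$ have coefficients $O(r^\gamma)$, and both $\nabla\mathcal Ed'$ and the zeroth order terms are $O(r^{\gamma-1})$. Therefore
\begin{equation}\label{XY}
D:X\to Y\mbox{ is bounded, and depends smoothly on such data.}
\end{equation}

First we move the points and the cones. Let $a=(y_i,C_i')$ be near $(x_i,C_i)$, and let $p=(g,b)$ be near $p_0$. Put $\Lambda_i(x)=y_i+g(y_i)^{-1/2}x$. Choose a smooth family of diffeomorphisms $G_{p,a}:M^\circ\to M-\{y_i\}$, depending on $p$ only through the $g(y_i)$, equal to the identity at the base point, and given far along each end by $\Lambda_i\circ(\mathrm{id}\times\Psi_{C_i'})\circ G_i$. The metric $g'=\rho^{-2}G_{p,a}^*g$ differs by $O(e^{-\epsilon t})$ from the pullback of the product metric by $\Psi_{C_i'}$, which is adapted. Let $\psi_a$ be $\hat\psi$ plus cutoffs of $\Psi_{C_i'}^*\hat\psi_{C_i'}-\hat\psi_{C_i}$ on the ends.

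Next we move the surface. For small $\eta\in\rho^\epsilon C^{1,\gamma}(\Sigma^\circ;N)$, put
\[
F=\exp\big(\mathcal E\eta+(\mathcal E\Theta)z\big),\qquad\Theta\in\rho^\epsilon C^\gamma(\Sigma^\circ;\mathrm{Hom}(N,TM)).
\]
The surface $F(\Sigma^\circ)=\exp\eta$ does not depend on $\Theta$, while $\Theta$ prescribes $dF|_N$. Take the value of $dF|_N$ for $\Theta=0$, project it onto the $g'$-normal plane of $\exp\eta$, and take the isometric factor in the polar decomposition. We choose $\Theta$ so that $dF|_N$ equals this isometry. Then $\Theta$ is a smooth pointwise function of $\eta$, $\nabla\eta$ and $g'\circ\exp\eta$. It vanishes when $\eta=0$ and $g'$ is adapted, so it has the stated decay. By construction, $F^*g'$ is adapted and has coefficients in $\mathcal A$. Define
\[
\mathcal F(p,a,\eta,\phi)=D_{F^*g',\,F^*G_{p,a}^*b}(\psi_a+\phi),\qquad\phi\in X_{\alpha+\epsilon}.
\]
Here the pullbacks of $E$ are identified with $E$ by parallel transport, using the fixed trivializations near the $x_i$. Each $C_i'$ is harmonic, so \eqref{XY} shows that $\mathcal F$ takes values in $Y_{\alpha+\epsilon}$. The map $\mathcal F$ is built from bounded linear maps, products, and compositions with smooth functions and with the coefficients of $p$. So it is $C^l$ when $p$ is measured in $C^{l+5}$, for every $l$.

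A zero of $\mathcal F$ is carried by $G_{p,a}\circ F$ to a $\Z/2$-harmonic spinor for $p$. This spinor, with its marked points, determines in turn $a$, $\eta$ and $\phi$. The neighborhoods of the base point in $\mathfrak M$ are, by definition, the sets of solutions for which $p$ and $a$ are close to their base values and $\eta$ and $\phi$ are small in the norms above.

Let $\mathcal L_\eta\psi$ be the derivative of $F^*\hat\psi$ in the direction $\eta$ at the base point. It has the form $\nabla_v\hat\psi+O(|v|+|\nabla v|)\hat\psi$, where
\[
v=\mathcal E\eta+(\mathcal E\dot\Theta)z,\qquad \dot\Theta=-(\nabla\eta)^T+O(|\eta|).
\]
So $\mathcal L_\eta\psi$ is locally in $H_V$, and $B(\mathcal L_\eta\psi)=\frac12\eta d$. Since $F^*\hat\psi$ is harmonic for the pulled back data, the derivative of $\mathcal F$ in $(\eta,\phi)$ is
\begin{equation}\label{lin}
\mathfrak L(\eta,\phi)=D(\phi-\mathcal L_\eta\psi).
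\end{equation}

\begin{pro}\label{schauder}
Let $\Phi\in H_V$ and $D\Phi\in Y$ on a ball of fixed small radius in $(M^\circ,\hat g)$. On a smaller ball, $\Phi=\phi-\mathcal L_\eta\psi$ with
\[
\rho^{\alpha+3/2}\|\eta\|_{C^{1,\gamma}}+\|\phi\|_X\le C(\|\Phi\|_{L^2}+\|D\Phi\|_Y),
\]
where $C$ is independent of the ball.
\end{pro}

We prove this in the appendix. The decomposition is unique, because $B(\Phi)$ determines $\eta$. Suppose that $\Phi\in(H_V)_{\alpha+\epsilon/2}$ and $D\Phi\in Y_{\alpha+\epsilon}$. The coefficients of $D$ converge at rate $\epsilon$, so Proposition \ref{cyl} b) improves the decay of $\Phi$ to order $\alpha+\epsilon$. By Proposition \ref{schauder}, $\Phi$ then comes from a unique pair $(\eta,\phi)$ in the domain of $\mathfrak L$. Thus $\mathfrak L$ has the same kernel as $D$ on $(H_V)_{\alpha+\epsilon/2}$, and its range is the intersection of the range of that operator with the dense subspace $Y_{\alpha+\epsilon}$. Hence $\mathfrak L$ is Fredholm, with the same cokernel, and its index is $\ind_{\alpha+\epsilon/2}=\ind_{\alpha+\epsilon}$.

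Let $\mathbb K_0$ and $\mathbb K_1$ be the kernel and cokernel of the derivative of $\mathcal F$ in $(a,\eta,\phi)$. The Banach implicit function theorem solves $\mathcal F=0$ modulo a complement of the range, and the remaining component is $f$. This proves Theorem \ref{kur}. Moreover,
\[
\dim\mathbb K_0-\dim\mathbb K_1=\ind_{\alpha+\epsilon}+\sum_i(4+\dim\mathcal C_i).
\]
So Theorem \ref{main} is reduced to the following proposition.

\begin{pro}\label{index}
$\ind_{\alpha+\epsilon}=\iota(\Sigma^\circ)-\sum_i\big(\sfl(C_i)+\frac12(1+\sigma(L_i)-\nul(L_i))\big)$.
\end{pro}

\section{Proof of Proposition \ref{index}}
We deform each end to the Hodge condition $V_H$ and close it with a ball containing a Seifert surface.

\subsection{Closed surfaces}
The condition on the resulting closed manifold need not be isomorphic to $N$. So we need a version of the formula \eqref{iota} of \cite{HPW} for all conditions. Euler numbers are taken with coefficients twisted by the orientations of $\Sigma$.

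\begin{pro}\label{closed}
If $M$ is closed and $\Sigma$ is smooth, the index of $D$ on $H_V$ is
\[
\tfrac14\big(p_1(\mathfrak g)-\sigma(M)+e(\Sigma)\big)+\tfrac12\chi(\Sigma)+e(V).
\]
\end{pro}
\begin{proof}
Cut along the boundary of a tubular neighborhood, and apply the Atiyah--Patodi--Singer theorem \cite{APS} to the outside. This shows that the index minus $\frac14(p_1(\mathfrak g)-\sigma(M))$ is a sum of terms, each depending only on the data near one component of $\Sigma$. Up to deformation, these data are determined by $(\Sigma,N,V)$. Indeed, $R^+\oplus R^-=Cl(T\Sigma\oplus\R e_r)\otimes_\C V$, where $\C=\langle1,e_3e_4\rangle$, and the module on the normal circle bundle is the pullback of $R^+\oplus R^-$. So it suffices to check one example for each $(\Sigma,N,V)$ with $\Sigma$ connected.

Let $\Sigma$ be oriented. Give $\Sigma$, $N$ and $V$ holomorphic structures, and let $M$ be the K\"ahler surface $\mathbb P(N\oplus\mathcal O)$. Let $\mathcal V$ be the pullback of $V$. Multiply its squared norm by $|s|^{-1}$, where $s$ is the section of $\mathcal O(\Sigma)$ defining $\Sigma$. Then $W=\Lambda^{0,*}\otimes\mathcal V$ is a module of the kind allowed in Section 2.1, with
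\[
p_1(\mathfrak g)=c^2,\qquad c=c_1(M)+2c_1(\mathcal V)-[\Sigma].
\]
The coefficients in $\Lambda^{0,0}\otimes\mathcal V$ form a condition isomorphic to $V$.

By Proposition \ref{local} a), $H_V$ consists of the pairs $(f,h)$ in degrees 0 and 2 with $f,\bar\partial f\in L^2$ and $h\in H^1$. This is the even part of the domain of $\bar\partial_{\max}+(\bar\partial_{\max})^*$. The equation $\bar\partial u=v$ for $L^2$-forms extends across a divisor. By H\"ormander's estimates, the $L^2$ Dolbeault complex is a fine resolution of $\mathcal V$ tensored with the multiplier ideal of the weight \cite[proof of Theorem 5.11]{De}. This ideal is trivial, since $|s|^{-1}$ is integrable. So the index is
\[
2\chi(M,\mathcal V)=\tfrac14\big((c+[\Sigma])^2-\sigma(M)\big).
\]
Substituting $c\cdot[\Sigma]=\chi(\Sigma)+2e(V)$ gives the formula.

If $\Sigma$ is not orientable, make this construction equivariantly on its orientation cover. The deck transformation acts freely and antiholomorphically on the ruled surface, and antilinearly on $W$. Passing to the quotient halves the kernel, the cokernel, and every term of the formula.
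\end{proof}

\subsection{The cap}
Let $F$ be a connected Seifert surface of $L$, pushed into $B^4$. Let $Z$ be the double cover of $B^4$ branched along $F$. Then $H^1(Z;\R)=0$ and $b_2(Z)=1-\chi(F)$, and the intersection form of $Z$ has signature $\sigma(L)$ and nullity $\nul(L)$ \cite{KT}. All of $H^2(Z;\R)$ is anti-invariant. Give $(B^4,F)$ a product end $t\to-\infty$.

\begin{pro}\label{cap}
With the condition $V_H$, and a small positive rate of decay on the end, $d+\sqrt2d^*$ has index
\[
b^+=b^+(Z)=\tfrac12\big(1-\chi(F)+\sigma(L)-\nul(L)\big).
\]
\end{pro}
\begin{proof}
We use Hodge theory on the branched cover, as in \cite{Te,HPW}. The pulled back metric on $Z$ is quasi-isometric to a smooth one, and the branch surface has zero capacity. So Stokes' theorem holds, with no contribution from $F$, for $L^2$-forms whose exterior derivatives off $F$ are $L^2$. Reduced $L^2$-cohomology is invariant under quasi-isometry. Hence, by \cite[Proposition 4.9]{APS}, the closed and coclosed $L^2$-forms represent the image of $H^*_c(Z)\to H^*(Z)$ isomorphically.

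Modulo $H^1$, the elements of $H_{V_H}$ and $H_{V_H^\dagger}$ are locally $\re(uz^{-1/2}dz\wedge dw)$ and $\re(uz^{-1/2}dz)$, with $u(x,r)\in H^1$. So $d$ and $d^*$ separately map them to $L^2$.

If $du+\sqrt2d^*\omega=0$, the two summands are orthogonal. So $u$ is parallel, hence zero, and $\omega$ is closed and self-dual. Conversely, a closed self-dual $L^2$-form is orthogonal to the range of the adjoint. It lies in $H_{V_H}$ by Proposition \ref{local} b), and it decays exponentially. Thus the kernel has dimension $b^+(Z)$.

An element of the cokernel is a 1-form $a$ with $d^*a=d^+a=0$ which converges exponentially to a closed and coclosed 1-form $a_\infty$ on the cross-section. Stokes' theorem gives $\int|da|^2=-\int da\wedge da=0$. Since $H^1(Z;\R)=0$, the form $a_\infty$ is exact and therefore zero. Then $a$ is a harmonic $L^2$-form of degree one, so $a=0$.
\end{proof}

On the end, the operator of Proposition \ref{cap} is $e_t(\partial_t+A_{\mathrm{sig}})$, where $A_{\mathrm{sig}}$ is the odd signature operator on $\Lambda^0\oplus\Lambda^1$ over $S^3$. Under the conformal change $g=e^{-2t}\hat g$, we have $d_g^*\omega=e^{2t}d^*_{\hat g}\omega$ for 2-forms. Substituting $u=e^{2t}\hat u$ therefore gives
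\[
A_{V_H}+2=A_{\mathrm{sig}}+2\Pi_0,
\]
where $\Pi_0$ is the projection onto functions. An element of the kernel of $A_{\mathrm{sig}}+s\Pi_0$ satisfies $du\pm*da=0$, which forces $u=0$. So this kernel is independent of $s$. Consequently there is no spectral flow from $A_{V_H}+2+\epsilon$ to $A_{\mathrm{sig}}+\epsilon$ when $\epsilon$ is small.

\subsection{Gluing}
In this subsection $d$ may be any nowhere zero coefficient which, after normalization, converges on the ends. On the $i$-th end, choose any path of conditions from $V_d$ to $V_H$, and let $\beta$ run from $\alpha_i+\epsilon$ to $-2-\epsilon$. Let $s_i$ be the spectral flow of $A_V-\beta$ along this path. Attach to the end a neck carrying this path, followed by the path to $A_{\mathrm{sig}}+\epsilon$, and then attach the cap.

We recover $M$ and $E$, with the closed surface $\Sigma'=\Sigma^\circ\cup\bigcup F_i$ and a condition $V'$. The glued operator is a Dirac operator plus a bounded term of order zero. Let $k_i$ be the relative Euler number of $\mathrm{Hom}_I(N,V')$ on the $i$-th neck and cap, with respect to the section $\eta\mapsto\eta d$. Then $e(V')=e(\Sigma')+\sum k_i$. Propositions \ref{cyl}, \ref{closed} and \ref{cap} give
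\begin{equation}\label{delta}
\ind_{\alpha+\epsilon}=\iota(\Sigma')-\sum_i\Delta_i,\qquad\Delta_i=s_i+b_i^+-k_i .
\end{equation}
In particular, $\Delta_i$ does not depend on the path.

Now take the path of Definition \ref{sf}, so that $s_i=\sfl(C_i)$. The Seifert framing extends over $F_i$. Hence $e(\Sigma')=e(\Sigma^\circ)$, and $k_i$ is the obstruction to extending $dw$ over $F_i$ as a nowhere zero $(1,0)$-form. This obstruction is $-\chi(F_i)$. Since $\iota(\Sigma')=\iota(\Sigma^\circ)+\frac12\sum\chi(F_i)$, the terms $\chi(F_i)$ in \eqref{delta} cancel, and Proposition \ref{index} follows. \qed

\section{Nodes and simple zeros}
\subsection{Multiple points}
For $m\ge2$, let $\mathcal C$ be the family of all cones $(\sqrt P,0)$ of Section 2.3 and their images under symmetries. Such a cone is given by a complex structure, $m$ complex lines and a quaternion. So $\dim\mathcal C=2+2m+4$.

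In \eqref{delta}, take the constant path of conditions, and let $F$ be the Milnor fiber $\{P=1\}$. The leading coefficient of $(\sqrt{P-1},0)$ extends the isomorphism $N\cong V_H$ over $F$, so $k=0$. The cover $Z$ is diffeomorphic to the Milnor fiber of $z^m+w^m+u^2$. By Brieskorn's formula \cite{Br}, $b^+=2\,\#\{i,j\ge1\mid i+j<m/2\}$, which is twice the number of monomials of degree less than $m/2-2$. The spectral flow counts the eigenvalues in $[-2,m/2]$. Put $\nu_P=\sum_{0<\beta\le m/2}\nu(\beta)$. Proposition \ref{spec} gives $\Delta=(m+1)(m+2)+2\nu_P$. So, relative to $\iota(\Sigma')$, the point lowers the virtual dimension by
\begin{equation}\label{mfold}
\Delta-4-\dim\mathcal C=m(m+1)-8+2\nu_P .
\end{equation}

\begin{pro}
For $m=2$, we have $\nu_P=3$ if the lines are not orthogonal, and $\nu_P=4$ if they are.
\end{pro}
\begin{proof}
We count the scalar eigenvalues $\le3$ according to their Hopf weight $k\in\Z$. For $k>0$, integration by parts shows that $\int|\nabla h|^2-k(k+2)\int|h|^2$ is a positive multiple of $\int|\bar\partial_bh|^2$, where $\bar\partial_b$ is the tangential Cauchy--Riemann operator. So we need $k=1$ and $h$ holomorphic. Since $h\in H^1$, it is a multiple of $\sqrt P$. Similarly, $k<0$ contributes only the conjugate of $\sqrt P$.

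For $k=0$, we count the eigenvalues $\le\frac34$ on the unit 2-sphere with two branch points; compare \cite{TW}. Reflection in a great circle through these points splits the problem into two problems on a hemisphere. Each has the Dirichlet condition on one of the two boundary arcs and the Neumann condition on the other. The second eigenvalue of either problem is at least the second Neumann eigenvalue, which is 2. The first eigenvalue is strictly increasing in the Dirichlet arc. It equals $\frac34$ for a half circle, with eigenfunction $\re z^{1/2}$. So we get one eigenvalue if the arcs are unequal, and two if they are equal. They are equal exactly when the lines are orthogonal.
\end{proof}

By \eqref{mfold}, a node costs 4 and a pair of orthogonal lines costs 6.

\subsection{Simple zeros}
By the list of scalar functions in Section 2.3, a spinor of degree $\frac32$ that is harmonic, locally $H^1$, and branched along a plane has the form
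\[
z^{1/2}d(x)+\bar z^{1/2}d'(x)+z^{3/2}c+\bar z^{3/2}c',
\]
with $d,d'$ linear. The Dirac equation forces $d'=0$ and determines $c'$ from $d$. So these spinors form a space of dimension 12. Write $d=x_1d_1+x_2d_2$. A \emph{simple zero} is a cone of this form in which $d_1,d_2$ are linearly independent over $\C=\langle1,I\rangle$. Letting the plane vary, we get a family of dimension 16.

\begin{pro}\label{sixteen}
For every simple zero, the eigenvalue $\frac32$ of $A_{V_d}$ has multiplicity 16.
\end{pro}
\begin{proof}
An eigenvector $\Phi$ has $B(\Phi)=\eta d$, with $\eta$ homogeneous of degree 1 on $\R^2$. Those with $\eta=0$ form the 12-dimensional space above. Infinitesimal rotations of the cone realize all four dimensions of linear $\eta$. So it suffices to show that $\eta$ is always linear, or equivalently that its Fourier transform $\hat\eta$ vanishes away from $0$.

Write the mode $K=0$ of $\Phi$ as $(z^{-1/2}u_1,\bar z^{-1/2}u_2)$, where $u_j=u_j(w,r)$. Then \eqref{flat} becomes
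\[
\partial_ru_1=2\partial_wu_2,\qquad\partial_ru_2=-2\partial_{\bar w}u_1 .
\]
The pair $(-\bar u_2,\bar u_1)$ is also a solution. Both solutions have polynomial growth, so their Fourier transforms in $w$ decay in $r$ at each frequency $\xi=|\xi|e^{i\varphi}\neq0$. For the first, this means $\hat u_2=ie^{i\varphi}\hat u_1$, and likewise for the second. At $r=0$ we have $(u_1,u_2)=(\eta d^+,\bar\eta d^-)$, so
\[
U=\begin{pmatrix}u_1&-\bar u_2\\u_2&\bar u_1\end{pmatrix}=\diag(\eta,\bar\eta)\,\mathbf d,\qquad \mathbf d=\begin{pmatrix}d^+&-\bar d^-\\d^-&\bar d^+\end{pmatrix}.
\]
The decay condition is $\ell\hat U=0$, where $\ell=(-ie^{i\varphi/2},e^{-i\varphi/2})$.

Regard $\mathbf d$ as a quaternion, and put $\mathbf i=\diag(i,-i)$. After multiplying on the right by $\mathbf d_1^{-1}$ and making an orientation preserving linear change of $x$, we have $\mathbf d=x_1+x_2\mathbf m$ with $\mathbf m$ a unit imaginary quaternion. The independence of $d_1,d_2$ says that $\mathbf m\ne\pm\mathbf i$. Let $(R,\tau)$ be polar coordinates in the new dual variables. Then $\varphi$ is an increasing function of $\tau$, with total increase $2\pi$. The matrix $Q=\diag(\hat\eta,\hat{\bar\eta})$ is homogeneous of degree $-3$, and $\ell\hat U=0$ becomes
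\[
\ell\big(\partial_RQ+R^{-1}\partial_\tau Q\,\mathbf m\big)=0 .
\]
Since $\ell'=\frac12\varphi'\ell\mathbf i$ and $\mathbf i$ commutes with $Q$, the row vector $y(\tau)=\ell Qe^{3\tau\mathbf m}|_{R=1}$ satisfies
\[
y'=\tfrac12\varphi'\,y\,q(\tau),\qquad q(\tau)=e^{-3\tau\mathbf m}\,\mathbf i\,e^{3\tau\mathbf m},\qquad y(2\pi)=-y(0).
\]
In particular $y$ is smooth and $|y|$ is constant. Suppose that $|y|=1$. Then $y$ is a path of length $\frac12\int\varphi'=\pi$ between antipodal points of $S^3$, so it is a geodesic. In arc length $s$, we have $y_{ss}=-y+yq_s$. Hence $q$ is constant, which contradicts $\mathbf m\neq\pm\mathbf i$. So $y=0$ and $Q=0$.
\end{proof}

Now apply \eqref{delta} with $F$ a disc and $\alpha=\frac32$, regarding $\Delta$ as a function of the injective linear map $d$. The coefficients of simple zeros form the connected dense set $GL_2(\C)$. By Proposition \ref{sixteen}, no eigenvalue crosses $\frac32$ over this set, so $\Delta$ has a constant value $\Delta_0$ there.

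For $d=wd_0$ and $d=\bar wd_0$, with $d_0\ne0$ constant, the condition $V_d$ is constant. By \eqref{plane}, $s=2+8+18=28$. Also $b^+=0$, and $k=1$ and $k=-1$ respectively. So $\Delta=27$ and $\Delta=29$. When we perturb either of these to a simple zero, the multiplicity of $\frac32$ drops from 18 to 16. At most two eigenvalues move above $\frac32$, so $\Delta$ decreases by 0, 1 or 2. Therefore
\[
\Delta_0\in[25,27]\cap[27,29].
\]
So a simple zero costs $27-4-16=7$. This completes the proof of Theorem \ref{explicit}. \qed

\section{Generic parameters}
\subsection{Proof of Theorem \ref{gen}}
For sections $\psi$ of $W^+$ and $\zeta$ of $W^-$, let $T(\psi,\zeta)$ be the symmetric part of $\langle e_j\nabla_k\psi,\zeta\rangle+\langle\psi,e_j\nabla_k\zeta\rangle$. If both are harmonic and $h$ is a compactly supported variation of the metric, the formula of Bourguignon and Gauduchon \cite{BG} gives
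\begin{equation}\label{BG}
\int\langle\dot D_h\psi,\zeta\rangle=-\frac14\int\langle h,T(\psi,\zeta)\rangle .
\end{equation}
Maier \cite{Mai} used this formula for ordinary harmonic spinors. Our cokernel is only a real vector space, so we must exclude the vanishing of $T$ for a single pair.

\begin{pro}\label{jets}
Fix $b$. For $g$ in a residual set $\mathcal G\subset\mathcal X$, no open subset of $M$ carries nowhere zero $\psi,\zeta$ with $D\psi=D\zeta=0$ and $T(\psi,\zeta)=0$.
\end{pro}
\begin{proof}
Regard these equations as a first order quasilinear system for the $10+4+4$ functions $(g,\psi,\zeta)$. At a given point, choose an orthonormal frame such that $\zeta$ is a multiple of $e_4\psi$. Consider the symbol at the covector $e^1$. The eight Dirac equations have independent symbols, by ellipticity. For the variation $h=e^2\otimes e^2-e^3\otimes e^3$, with $\psi$ and $\zeta$ fixed, the symbol of the variation of the spin connection is
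\[
\dot\nabla_2=\tfrac14e_2e_1,\qquad\dot\nabla_3=-\tfrac14e_3e_1,\qquad\dot\nabla_1=\dot\nabla_4=0 .
\]
Thus $\sum e_j\dot\nabla_j=0$, while $e_2\dot\nabla_3+e_3\dot\nabla_2=-\frac12e_1e_2e_3$. So this variation is annihilated by the Dirac symbols, but changes $T_{23}$ by a nonzero multiple of $\langle e_4\psi,\zeta\rangle\ne0$.

Therefore nine of the equations can locally be solved for the $x_1$-derivatives of nine unknowns. Differentiating them gives $9\binom{k+3}4$ independent equations on $k$-jets. So the $k$-jets of solutions lie in countably many manifolds of dimension
\[
4+18\tbinom{k+4}4-9\tbinom{k+3}4 .
\]
For large $k$ this is less than $10\binom{k+4}4$, the fiber dimension of the bundle of $k$-jets of metrics. By Thom's transversality theorem, the $k$-jet of a generic metric misses the projections of these manifolds.
\end{proof}

Consider a chart centered at a conical spinor $\psi$ whose metric is in $\mathcal G$. A nonzero element $\zeta$ of the cokernel of $\mathfrak L$ is harmonic on the connected set $M-\Sigma$. By unique continuation, $\psi$ and $\zeta$ are both nowhere zero on some ball. By \eqref{BG} and Proposition \ref{jets}, $\zeta$ pairs nontrivially with a variation of the metric supported in that ball. So, after shrinking the chart, $f$ is a submersion in the metric directions. By Sard's theorem, the metrics for which $f((g,b),\cdot)$ is not transverse to $0$ form a meagre set.

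It remains to see that countably many charts suffice. Fix a rational $\epsilon$ and integers $j,k$. Consider the conical spinors with metric in $\mathcal G$ that have rate $2\epsilon$, virtual dimension $k$, and no eigenvalue in any $(\alpha_i,\alpha_i+\epsilon]$. Require also that $j$ bound the reciprocal of the tubular radius of $\Sigma^\circ$, the reciprocal of the normalized leading coefficient, and the norms up to order ten of $\Sigma^\circ$, of $\hat\psi\in X^\infty_\alpha$, and of the data in Definition \ref{conical}. Give this set the topology of convergence of $g$, of the points and cones, of $\Sigma$ in the Hausdorff distance, and of $\psi\otimes\psi$ in $C^0$. This topology is separable and metrizable.

The bounds have more derivatives and a faster rate than the norms of Section 2.4. So, by the Arzel\`a--Ascoli theorem, a convergent sequence in this set has coordinates $(\eta,\phi)\to0$ in the chart centered at its limit. Hence the set is covered by countably many charts centered at its own points, all of virtual dimension $k$. Taking the union over $\epsilon,j,k$ proves Theorem \ref{gen}. \qed

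\subsection{Proof of Corollary \ref{persist}}
Let $\mathcal C$ be the orbit of $C$. Choose $g$ and $b$ flat near a point $x_1$. Inside a ball in $M$, close up the truncated cone over $L$ with a Seifert surface, and add $k$ unknotted spheres. Call the result $\Sigma$. A bundle $\mathcal I$ exists because $\Sigma$ lies in a ball. Each sphere adds 1 to $\iota(\Sigma^\circ)$, so for large $k$ the number in Proposition \ref{index} is nonnegative.

We first construct one solution. The leading coefficient of $\psi_C$ extends over $\Sigma^\circ$ without zeros, because it is a section of a rank 4 bundle. Patch $\psi_C$ with $z^{1/2}d$. The operator $\partial_r+K/r$ can be inverted term by term on polyhomogeneous series, pointwise along $\Sigma$. Successive corrections and Borel summation therefore give a nondegenerate $\psi$ near $\Sigma$, equal to $\psi_C$ near $x_1$, with $D\psi=O(r^\infty)$. Extend $\psi$ over $M-\Sigma$ with transverse zeros. Near these zeros, make $g$ and $b$ flat and make $\psi$ linear and harmonic. This is possible for zeros of either sign, using $du\cdot\zeta_0$ with $u$ a harmonic quadratic form and $\zeta_0$ constant.

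Under Clifford multiplication,
\[
\mathrm{Hom}(W^+,W^-)=T^*M\oplus(T^*M\otimes\mathfrak g)
\]
is an orthogonal sum, and every nonzero element of the first summand is invertible. Hence an element of $T^*M\otimes\mathfrak g$ can take arbitrary prescribed values on any two independent spinors. In particular, let $\dot b$ be the pointwise least norm solution of $\dot b\cdot\psi=-D\psi$. It vanishes near $x_1$ and near the zeros, and to infinite order along $\Sigma$. So it is smooth on $M$, and $\psi$ is harmonic for $b+\dot b$.

Next we remove the cokernel of $D$ on $(H_V)_{\alpha+\epsilon}$. Suppose that it contains $\zeta\ne0$. The index is nonnegative, so the kernel contains some $\Phi\neq0$. If $\Phi=u\psi$ on an open set, then $du\cdot\psi=0$, and unique continuation makes $\Phi$ a constant multiple of $\psi$. This contradicts the decay of $\Phi$. So there is a ball on which $\zeta\ne0$ and $\Phi,\psi$ are independent. Choose a new $\dot b$, supported there, with $\dot b\cdot\psi=0$ and $\int\langle\dot b\cdot\Phi,\zeta\rangle\ne0$. Adding a small multiple of $\dot b$ to the connection keeps $\psi$ harmonic and lowers the dimension of the cokernel. After finitely many steps $\mathbb K_1=0$, and Theorem \ref{kur} gives solutions for all nearby parameters. \qed

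\section{Appendix: Proof of Proposition \ref{schauder}}
Away from $\Sigma$ this is the interior Schauder estimate. Near $\Sigma$, rescale $\hat\psi$ so that $|d|$ is comparable to 1, and normalize $\|\Phi\|_{L^2}+\|D\Phi\|_Y\le1$. All constants below are uniform along the ends. Recall from \eqref{lin} that $\|D\mathcal L_\eta\psi\|_Y\le C\|\eta\|_{C^{1,\gamma}}$.

Fix $x_0\in\Sigma$, and let $[\cdot]_s$ refer to annuli around $x_0$. Let $D_0$ be the flat operator at $x_0$, with the constant condition $V(x_0)$. We identify $V$ with $V(x_0)$ by an automorphism $1+O(|x-x_0|)$, as in Proposition \ref{cyl}. After rescaling an annulus of radius $s$ to unit size, $D-D_0:H_V\to L^2$ has norm $O(s)$. So Proposition \ref{local} gives
\begin{equation}\label{err}
[D_0\Phi]_s\le C\big([D\Phi]_s+[\Phi]_s\big),
\end{equation}
with slightly larger annuli on the right. We know that $[D\Phi]_s=O(s^{\gamma-1/2})$ and $[\Phi]_s=O(s^{-2})$. Apply Proposition \ref{cyl} b), first with $\beta_2=-1$ and then with $\beta_2=0$. By \eqref{plane}, we obtain $c_0\in V(x_0)$ with $[\Phi-z^{-1/2}c_0]_s=O(1)$.

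Choose a constant $\eta_0$ with $\frac12\eta_0d(x_0)=-c_0$. Then $\Phi'=\Phi+\mathcal L_{\eta_0}\psi$ satisfies $[\Phi']_s=O(1)$ and $D\Phi'\in Y$. Apply \eqref{err} and Proposition \ref{cyl} b) to $\Phi'$, with $\beta_2=\frac12+\gamma$. Up to $O(s^{1/2+\gamma})$, the section $\Phi'$ is a homogeneous solution of degree $\frac12$.

By \eqref{plane}, such solutions form a space of dimension 8. Four dimensions are given by $z^{1/2}d'$ with $d'$ constant. The other four are the leading terms of $\mathcal L_\eta\psi$ for $\eta$ linear in $x-x_0$, which are infinitesimal rotations of $z^{1/2}d(x_0)$. Hence there are an affine $\eta_{x_0}$ and a constant $d'_{x_0}$, both uniformly bounded, such that
\begin{equation}\label{jet}
[\Phi+\mathcal L_{\eta_{x_0}}\psi-z^{1/2}d'_{x_0}]_s\le Cs^{1/2+\gamma}.
\end{equation}
Summing over annuli gives the same bound on balls.

The leading terms just described are linearly independent. So, for affine $\eta$, constant $d'$ and small $s$, the quantity $[\mathcal L_\eta\psi-z^{1/2}d']_s$ is comparable to $s^{-1/2}|\eta(x_0)|+s^{1/2}(|\nabla\eta|+|d'|)$. Comparing \eqref{jet} at two points $x_0,x_0'$ at distance $s$, we get
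\[
|\eta_{x_0}-\eta_{x_0'}|(x_0)\le Cs^{1+\gamma},\qquad|\nabla\eta_{x_0}-\nabla\eta_{x_0'}|+|d'_{x_0}-d'_{x_0'}|\le Cs^\gamma .
\]
Therefore $\eta(x)=\eta_x(x)$ is bounded in $C^{1,\gamma}$ and has 1-jets $\eta_x$, and $d'(x)=d'_x$ is bounded in $C^\gamma$.

Put $\phi'=\Phi+\mathcal L_\eta\psi-z^{1/2}\mathcal Ed'$. Then $D\phi'$ is bounded in $Y$. Consider a ball of radius $3r/4$ whose center has distance $r$ from $\Sigma$ and nearest point $x_0$. On this ball, $\mathcal L_{\eta-\eta_{x_0}}\psi$ and $z^{1/2}(\mathcal Ed'-d'_{x_0})$ are $O(r^{1/2+\gamma})$. By \eqref{jet}, the root mean square of $\phi'$ there is also $O(r^{1/2+\gamma})$. The rescaled interior Schauder estimate now bounds $\phi'$ in $r^{1/2+\gamma}C^1_e$. So $\phi=z^{1/2}\mathcal Ed'+\phi'$ is bounded in $X$, as claimed. \qed

\end{document}
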